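\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cp}{\mathcal{C}_p}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\nb}{\overline{n}}
\newcommand{\mb}{\overline{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{pb}{Problem}

\begin{document}

\title{Coarse Lipschitz rigidity of asymptotic-$\ell_p$ spaces and of tree estimates}
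\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$. We prove that a Banach space which coarse Lipschitz embeds into a reflexive asymptotic-$\ell_p$ space is itself reflexive and asymptotic-$\ell_p$, and we give a purely metric characterization of this class. More generally, for $p\le q<\infty$, the class of reflexive spaces with upper $\ell_p$ and lower $\ell_q$ tree estimates is stable under coarse Lipschitz embeddings. These results follow from a linearization theorem for arbitrary weakly null trees of finite height in a space with Hamming concentration.
\end{abstract}

\maketitle

\section{Introduction}

In 1976, Ribe \cite{R} proved that the finite-dimensional subspaces of a Banach space are determined, up to a constant, by its large scale geometry. The corresponding infinite-dimensional invariant is the asymptotic structure $(\{X\}_k)_k$ of Maurey, Milman and Tomczak-Jaegermann \cite{MMT}, which records the branches of weakly null trees (definitions are given in Section 2). Little is known about its behaviour under nonlinear embeddings, and the lack of an asymptotic counterpart of Ribe's theorem is stressed in \cite{BL} and \cite{CFL}.

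The main tools control weakly null sequences and arrays. The concentration inequality of Kalton and Randrianarivony \cite{KR} gives upper estimates for spreading and asymptotic models (see \cite{BL}), and Kalton \cite{K1} obtained lower estimates for spreading models. For $p=\infty$ arrays are enough, by a theorem of Freeman, Odell, Sari and Zheng \cite{FOSZ}. In this way Baudier, Lancien, Motakis and Schlumprecht \cite{BLMS1} proved that reflexive asymptotic-$c_0$ spaces form a coarsely rigid class and characterized it metrically. Fovelle \cite{F1} then studied concentration beyond the reflexive setting. For $p<\infty$ this route is closed: a reflexive space whose asymptotic models are all $\ell_p$ need not be asymptotic-$\ell_p$ \cite[Section 5]{BLMS2}, and Hamming concentration implies no upper tree estimate at all \cite{F2}.

The aim of this paper is to deal with trees directly. Our main result is the following.

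\begin{theorem}\label{A}
Let $1<p\le q<\infty$ and let $Y$ be a reflexive Banach space satisfying upper $\ell_p$ and lower $\ell_q$ tree estimates. If a Banach space $X$ coarse Lipschitz embeds into $Y$, then $X$ is reflexive and satisfies upper $\ell_p$ and lower $\ell_q$ tree estimates.

In particular, the class of reflexive asymptotic-$\ell_p$ spaces is stable under coarse Lipschitz embeddings, and hence under uniform homeomorphisms.
\end{theorem}

The union of these classes over $p$ and $q$ consists of the spaces having an equivalent norm with property $(\beta)$. Baudier, Kalton and Lancien \cite{BKL} proved that this union is stable (see also \cite{DKLR}); what is new is that both exponents are preserved exactly. Upper tree estimates were known to be stable under coarse Lipschitz \emph{equivalences} \cite{GKL,CFL}, through the Gorelik principle, which needs surjectivity. Theorem \ref{A} concerns trees of finite height, and this cannot be avoided: Kalton \cite{K2} built a space that is uniformly homeomorphic to an $\ell_p$-sum of finite-dimensional spaces but embeds linearly into no such sum.

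We deduce Theorem \ref{A} from a linearization theorem, in which the target need not be asymptotically smooth. It says that each asymptotic space of $X$ is obtained by folding in two an asymptotic space of $Y$.

\begin{theorem}\label{B}
Let $X$ have property HFC$_r$ for some $r>1$, and let $Y$ be reflexive with lower $\ell_q$ tree estimates for some $q<\infty$. Assume that $X$ coarse Lipschitz embeds into $Y$ with distortion $D$ or, more generally, that $X$ is $D$-representable in $Y$. Then for every $(e_j)_{j=1}^k\in\{X\}_k$ there are $(g_i)_{i=1}^{2k}\in\{Y\}_{2k}$ and $b_1,\dots,b_{2k}\ge0$ such that, for all $a\in\R^k$,
\[
\Big\|\sum_{j=1}^k a_je_j\Big\|\le\Big\|\sum_{j=1}^k a_j\big(b_jg_j+b_{2k+1-j}\,g_{2k+1-j}\big)\Big\|\le D\Big\|\sum_{j=1}^k a_je_j\Big\| .
\]
\end{theorem}

Representability (Definition \ref{rep}) is a purely metric notion of Ramsey type. It gives the following characterization, where $\Cp=(\sum_n\ell_\infty^n)_{\ell_p}$.

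\begin{theorem}\label{C}
Let $1<p<\infty$. A Banach space is reflexive and asymptotic-$\ell_p$ if and only if it is $D$-representable in $\Cp$ for some $D\ge1$.
\end{theorem}

Let us describe the difficulty. When a point moves in the direction of one node of a weakly null tree, its image may move at a much earlier or a much later place in $Y$. A whole branch could therefore be sent into a single finite-dimensional block, about which the asymptotic structure of $Y$ says nothing. We rule out early movements by building base points at which translation along a node is almost the same as an increasing relabelling of the tree. We separate the late movements by averaging over many scales.

Section 2 contains the definitions. In Section 3 we derive Theorems \ref{A} and \ref{B} from Proposition \ref{key}, and Section 4 is devoted to Theorem \ref{C}. The construction that proves Proposition \ref{key} occupies the last section.

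\section{Definitions and notation}

\subsection{Basic definitions}
Banach spaces are real, and $X$, $Y$ are infinite-dimensional. We write $B_X$, $S_X$ and $\cof(X)$ for the unit ball, the unit sphere and the set of closed finite-codimensional subspaces of $X$. The letter $\M$ always denotes an infinite subset of $\N$, and $[\M]^k$ is the set of increasing $k$-tuples from $\M$. For a set $\Omega$, $c_{00}(\Omega)$ is the space of finitely supported real functions on $\Omega$. A permutation $\rho$ of $\Omega$ acts on it by $\rho z=z\circ\rho^{-1}$.

\subsection{Metric embeddings}
We say that $X$ \emph{coarse Lipschitz embeds into $Y$ with distortion $D\ge1$} if there is $f:X\to Y$ such that
\begin{equation}\label{cl}
\|x-x'\|-1\le\|f(x)-f(x')\|\le D\|x-x'\|+1
\end{equation}
for all $x,x'$. Any coarse Lipschitz embedding takes this form after rescaling.

\begin{definition}\label{rep}
We say that $X$ is \emph{$D$-representable} in $Y$ if, for every $k$ and every finite family of bounded maps $h_i:[\N]^k\to X$, there are $\M$ and a map $f:\bigcup_i h_i([\M]^k)\to Y$ satisfying \eqref{cl} on its domain.
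\end{definition}

\subsection{Asymptotic properties}
Following \cite{MMT}, a normalized monotone basis $(e_j)_{j=1}^k$ belongs to $\{X\}_k$ if, for every $\eps>0$,
\[
\forall X_1\in\cof(X)\ \exists x_1\in S_{X_1}\ \cdots\ \forall X_k\in\cof(X)\ \exists x_k\in S_{X_k}
\]
such that $(x_j)$ is $(1+\eps)$-equivalent to $(e_j)$. We write $\|a\|_e=\|\sum a_je_j\|$.

We need two standard facts (see \cite[Section 3]{BLMS1}). First, $\{X\}_k$ is compact. Second, if $X$ is reflexive, $(e_j)\in\{X\}_k$ and $\eps>0$, then there is a \emph{weakly null tree} $(x_{\nb})$ in $S_X$, indexed by $\bigcup_{j=1}^k[\N]^j$, whose branches $(x_{(n_1,\dots,n_j)})_{j=1}^k$ are all $(1+\eps)$-equivalent to $(e_j)$. Here weakly null means that each sequence $(x_{(n_1,\dots,n_{j-1},n)})_n$ is weakly null.

The space $X$ satisfies \emph{upper $\ell_p$}, respectively \emph{lower $\ell_q$, tree estimates} with constant $C$ if
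\[
\|a\|_e\le C\|a\|_p,\qquad\text{respectively}\qquad\|a\|_q\le C\|a\|_e,
\]
for all $k$, all $(e_j)\in\{X\}_k$ and all $a\in\R^k$. It is \emph{asymptotic-$\ell_p$} if both hold with $q=p$. It has the \emph{tree-$p$-Banach--Saks property} if $\|a\|_e\le Ck^{1/p}\|a\|_\infty$ for the same data. For reflexive spaces, the upper estimates and this last property agree with those defined through trees in \cite{F1}.

\subsection{Hamming concentration}
Equip $[\N]^k$ with the Hamming distance $|\{j:n_j\ne m_j\}|$. The space $X$ has \emph{property HFC$_r$}, where $1<r<\infty$, if there is $\lambda$ such that, for every $k$ and every Lipschitz map $h:[\N]^k\to X$, some $\M$ satisfies
\[
\diam h([\M]^k)\le\lambda k^{1/r}\Lip(h).
\]
A reflexive space with upper $\ell_r$ tree estimates, or only with the tree-$r$-Banach--Saks property, has HFC$_r$ \cite{KR,Ca}. A Banach space with HFC$_r$ is reflexive \cite{BKL}. Both results are stated in this form in \cite[Section 2.5]{F1}.

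If $X$ is $D$-representable in $Y$ and $Y$ has HFC$_r$, then so does $X$. Indeed, we may assume that $\Lip(h)=1$, and then $f\circ h$ is $(D+1)$-Lipschitz on some $[\M]^k$.

\subsection{Iterated limits}
The following formalism expresses the decomposition by successive weak limits used in \cite{KR}. Let $\U$ be a free ultrafilter on $\N$ and let $\Omega$ be a linearly ordered set. We denote by $\B(\Omega,Y)$ the space of bounded functions $\varphi:\N^\Omega\to Y$ that depend on finitely many of the variables $n_\omega$. If these are indexed by $\omega_1<\dots<\omega_l$, we put
\[
\|\varphi\|=\lim_{n_{\omega_1},\,\U}\cdots\lim_{n_{\omega_l},\,\U}\|\varphi(n)\| .
\]
This is a seminorm, and it is not affected by dummy variables.

A property of finitely many variables holds \emph{generically} if the same iterated limit of its indicator is $1$. Generically, the variables are increasing and lie in any prescribed member of $\U$. By the ultrafilter proof of Ramsey's theorem, a property that holds generically holds for all increasing tuples from some $\M$.

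Let $Y$ be reflexive and let $\Gamma$ be an initial segment of $\Omega$. We define $E_\Gamma\varphi$ by taking weak limits along $\U$ in the variables outside $\Gamma$, the last variable first. The operators $E_\Gamma$ are linear contractions, and $E_\Gamma E_{\Gamma'}=E_{\Gamma\cap\Gamma'}$. For an order automorphism $\rho$ of $\Omega$ we put $(\rho\varphi)(n)=\varphi(n\circ\rho)$. This only renames the variables, keeping their order, so
\begin{equation}\label{inv}
E_\Gamma(\rho\varphi)=E_\Gamma\varphi\qquad\text{if $\rho$ fixes $\Gamma$ pointwise.}
\end{equation}

\begin{lemma}\label{blocks}
Let $Y$ be reflexive, let $\Gamma_0\subset\dots\subset\Gamma_l$ be initial segments, and let $\varphi_i$ be in the range of $E_{\Gamma_i}-E_{\Gamma_{i-1}}$. There is $(g_i)\in\{Y\}_l$ such that $\|\sum a_i\varphi_i\|=\big\|\sum a_i\|\varphi_i\|g_i\big\|$ for all $a\in\R^l$.
\end{lemma}

\begin{proof}
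If $\|\varphi_i\|=0$, insert a new variable $\omega$ in $\Gamma_i\setminus\Gamma_{i-1}$ and replace $\varphi_i$ by $y_{n_\omega}$, where $(y_n)$ is normalized and weakly null. We may thus assume that $\|\varphi_i\|=1$ for all $i$. Then $(\varphi_i)$ is a normalized monotone basis, and we show that it belongs to $\{Y\}_l$.

Generically, $\big|\|\sum a_i\varphi_i(n)\|-\|\sum a_i\varphi_i\|\big|\le\eps\|a\|_\infty$ for all $a$. Choose the variables in $\Gamma_0$, then those in $\Gamma_1\setminus\Gamma_0$, and so on, in such a way that this property still holds generically in the remaining variables. The function $\varphi_i$ depends only on the variables in $\Gamma_i$, and $E_{\Gamma_{i-1}}\varphi_i=0$. So, given $Y_i\in\cof(Y)$ at step $i$, we can also make $\varphi_i(n)$ as close to $Y_i$ as we wish. A small perturbation gives the required vectors in $S_{Y_i}$.
\end{proof}

\begin{lemma}\label{array}
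Let $X$ have HFC$_r$ and let $1<s<r$. There is $C_X\ge1$, independent of $\U$, such that for all weakly null sequences $(y^i_n)_n$ in $B_X$ and all $a\in\R^l$,
\[
\lim_{n_1,\,\U}\cdots\lim_{n_l,\,\U}\Big\|\sum_{i=1}^l a_iy^i_{n_i}\Big\|\le C_X\|a\|_s .
\]
\end{lemma}

\begin{proof}
Suppose first that $\|a\|_\infty\le1$, so that $h(\nb)=\sum a_iy^i_{n_i}$ is $2$-Lipschitz. If the limit exceeds $c$, then $\|h\|>c$ on some $[\M]^l$. After shrinking $\M$, we also have $\diam h([\M]^l)\le2\lambda l^{1/r}$. Since $0$ is in the weak closure of $h([\M]^l)$, we get $c\le2\lambda l^{1/r}$.

Now let $\|a\|_s=1$. For $j\ge1$, at most $2^{js}$ coefficients satisfy $2^{-j}<|a_i|\le2^{1-j}$. Hence the limit is at most $4\lambda\sum_{j\ge1}2^{-j(1-s/r)}$.
\end{proof}

\section{Stability under coarse Lipschitz embeddings}

\subsection{Statements}
The following proposition is proved in Section 5.

\begin{prop}\label{key}
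Under the assumptions of Theorem \ref{B}, let $(e_j)\in\{X\}_k$ and $N\in\N$. There are a free ultrafilter $\U$, an ordered set $\Omega$, initial segments $\Gamma_0\subset\dots\subset\Gamma_{2k}$ and a map $G:\{0,\dots,N\}^k\to\B(\Omega,Y)$ with $G(0)=0$ such that the following holds. If $\sD_i=E_{\Gamma_i}-E_{\Gamma_{i-1}}$ and $V_j$ is the range of $\sD_j+\sD_{2k+1-j}$, then
\begin{itemize}
\item[(i)] $\|a-a'\|_e-2\le\|G(a)-G(a')\|\le D\|a-a'\|_e+2$ for all $a,a'$;
\item[(ii)] $\dist(G(a')-G(a),V_j)\le1/N$ whenever $a'-a$ is the $j$-th unit vector.
\end{itemize}
\end{prop}

To pass to a linear map, we use the differentiation argument of Heinrich and Mankiewicz \cite{HM}. We include it because we must keep track of the subspaces.

\begin{lemma}\label{diff}
Let $V_1,\dots,V_k$ be closed subspaces of a Banach space $V$. Let $G:[0,1]^k\to V$ satisfy $\|a-a'\|_e\le\|G(a)-G(a')\|\le D\|a-a'\|_e$, and assume that $G(a)-G(a')\in V_j$ whenever $a-a'$ is parallel to the $j$-th axis. Then for every $\eps>0$ there are $v_j\in V_j$ such that
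\[
(1-\eps)\|a\|_e\le\Big\|\sum a_jv_j\Big\|\le D\|a\|_e\qquad(a\in\R^k).
\]
\end{lemma}

\begin{proof}
Let $(v_i^*)$ be a sequence in $B_{V^*}$ that norms the span of the range of $G$, and put $G_i=v_i^*\circ G$. Fix $b\in\mathbb Q^k$. On almost every line of direction $b$, for all segments in the cube,
\[
\tau\|b\|_e\le\sup_i|G_i(a+\tau b)-G_i(a)|\le\int_0^\tau\sup_i|\nabla G_i(a+ub)\cdot b|\,du .
\]
So $\sup_i|\nabla G_i\cdot b|\ge\|b\|_e$ almost everywhere. Choose an interior point $a_0$ at which this holds for all rational $b$, and which is a Lebesgue point of every $\nabla G_i$.

For small $\tau$, let $T_\tau$ be the derivative at $a_0$ of the $C^1$ map
\[
a\mapsto\tau^{-k}\int_{[0,\tau]^k}G(a+u)\,du .
\]
Then $\|T_\tau b\|\le D\|b\|_e$. The $j$-th partial derivative is an average of difference quotients of $G$ in the $j$-th direction, so it lies in $V_j$. Finally, $v_i^*(T_\tau b)\to\nabla G_i(a_0)\cdot b$ as $\tau\to0$, so $\liminf\|T_\tau b\|\ge\|b\|_e$ for rational $b$. By equicontinuity, the partial derivatives have the required property when $\tau$ is small.
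\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For each $N$, Proposition \ref{key} gives a seminormed space $\B_N$, subspaces $V_{N,j}$ and a map $G_N$. Let $V$ be the Banach space ultraproduct of the $\B_N$ along a free ultrafilter, and let $V_j\subset V$ be that of the $V_{N,j}$. For $a\in[0,1]^k$ put
\[
G(a)=\big(N^{-1}G_N(\lfloor Na\rfloor)\big)_N\in V .
\]
By (i) and (ii), Lemma \ref{diff} applies to $G$. Taking representatives of the $v_j$, we find $N$ and $y_j\in V_{N,j}$ such that
\[
(1-2\eps)\|a\|_e\le\Big\|\sum a_jy_j\Big\|\le(D+\eps)\|a\|_e\qquad(a\in\R^k).
\]
We have $y_j=\varphi_j+\varphi_{2k+1-j}$, where $\varphi_j=\sD_jy_j$ and $\varphi_{2k+1-j}=\sD_{2k+1-j}y_j$. Lemma \ref{blocks} gives the conclusion with constants $1-2\eps$ and $D+\eps$, and with $b_i=\|\varphi_i\|\le2(D+\eps)$. Now let $\eps\to0$, using the compactness of $\{Y\}_{2k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
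We only use that $X$ is $D$-representable in $Y$ for some $D$. Since $Y$ has HFC$_p$, so does $X$. Thus $X$ is reflexive and Theorem \ref{B} applies to every $(e_j)\in\{X\}_k$. Testing its conclusion on the unit vectors, and using that $(g_i)$ is monotone, we get
\begin{equation}\label{b}
1\le b_j+b_{2k+1-j}\le3D\qquad(1\le j\le k).
\end{equation}
If $Y$ satisfies both tree estimates with constant $C$, it follows that
\[
(2CD)^{-1}\|a\|_q\le\|a\|_e\le3CD\|a\|_p .\qedhere
\]
\end{proof}

\begin{corollary}
Let $Y$ be reflexive with lower $\ell_q$ tree estimates, where $q<\infty$, and let $X$ coarse Lipschitz embed into $Y$.
\begin{itemize}
\item[(i)] If $X$ has HFC$_r$ for some $r>1$, then $X$ satisfies lower $\ell_q$ tree estimates.
\item[(ii)] If $Y$ has the tree-$p$-Banach--Saks property, $1<p<\infty$, then so does $X$.
\end{itemize}
\end{corollary}

\begin{proof}
In case (ii), $X$ has HFC$_p$. Both statements now follow from Theorem \ref{B} and \eqref{b}.
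\end{proof}

\subsection{Related questions}
Our proof needs a lower estimate in $Y$. It says nothing about targets that are only reflexive and asymptotically uniformly smooth, which are the subject of \cite[Problem 4]{F1}. It also leaves the following two questions.

\begin{pb}
Can one take $b_{k+1}=\dots=b_{2k}=0$ in Theorem \ref{B}, possibly with a larger distortion depending only on $X$ and $Y$?
\end{pb}

\begin{pb}
Does a space that coarse Lipschitz embeds into a quasi-reflexive asymptotic-$\ell_p$ space have to be asymptotic-$\ell_p$?
\end{pb}

\section{Asymptotic-$\ell_p$ spaces}

\begin{proof}[Proof of Theorem \ref{C}]
The space $\Cp$ is reflexive and asymptotic-$\ell_p$, and the proof of Theorem \ref{A} only used representability. This gives one implication.

Conversely, let $X$ be reflexive and asymptotic-$\ell_p$ with constant $C$. Let $h_i:[\N]^k\to X$ be finitely many bounded maps. Extend them by zero to elements of $\B(\{1,\dots,k\},X)$, and write $E_j$ for $E_{\{1,\dots,j\}}$. Put $d_{i,0}=E_0h_i$ and $d_{i,j}=(E_j-E_{j-1})h_i$. Let $X_0$ be the span of the vectors $d_{i,0}$. For $m\ge1$, let $X_m$ be the span of all the vectors $d_{i,j}(n_1,\dots,n_j)$ with $n_1<\dots<n_j=m$. These spaces are finite-dimensional. Let $\tilde h_i(\nb)\in(\sum_{m\ge0}X_m)_{\ell_p}$ have coordinate $d_{i,0}$ at $0$, coordinate $d_{i,j}(n_1,\dots,n_j)$ at $n_j$, and $0$ elsewhere.

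Fix $i$, $i'$ and one of the finitely many relative positions of two tuples $\nb,\mb\in[\N]^k$. Regard $\varphi=h_i(\nb)-h_{i'}(\mb)$ as a function of the increasing enumeration of $\nb\cup\mb$. The coordinates of $\tilde h_i(\nb)-\tilde h_{i'}(\mb)$ on $\{0\}\cup\nb\cup\mb$ are the values of $E_0\varphi$ and of the $(E_j-E_{j-1})\varphi$. By Lemma \ref{blocks}, the quantities
\[
\|\varphi\|\qquad\text{and}\qquad\Big(\|E_0\varphi\|^p+\sum_j\|(E_j-E_{j-1})\varphi\|^p\Big)^{1/p}
\]
are within a factor $C'=1+2C$ of each other.

Hence, given $\eps>0$, generically each of $\|h_i(\nb)-h_{i'}(\mb)\|$ and $\|\tilde h_i(\nb)-\tilde h_{i'}(\mb)\|$ is at most $C'$ times the other plus $\eps$. For some $\M$, this holds for all $i,i'$ and all $\nb,\mb\in[\M]^k$. Choose one representation $h_i(\nb)$ of each point of $\bigcup_ih_i([\M]^k)$, and send that point to $C'\tilde h_i(\nb)$. The space $(\sum X_m)_{\ell_p}$ embeds linearly into $\Cp$ with distortion $2$. For small $\eps$ we obtain \eqref{cl} with $D=2C'^2$.
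\end{proof}

\section{Construction of the base points}

This section is devoted to the proof of Proposition \ref{key}. Fix $s\in(1,r)$ and take $C_X$ from Lemma \ref{array}. Let $C$ be the constant of the lower $\ell_q$ tree estimates of $Y$. We set
\[
A=DC_X,\qquad\eta=\frac1{6kN(N+1)^k},
\]
and we fix integers $K\ge(4CA/\eta)^q$ and $Q\ge12AkN/\eta$. The objects built in the first three subsections depend only on these numbers. The ultrafilter and the map $f$ are chosen afterwards.

\subsection{A forest}
A \emph{forest of height $k$} is a set $T=\{1,\dots,L\}$ with a partial order $\preceq$ such that $t\preceq u$ implies $t\le u$, and each set $\{t:t\preceq u\}$ is a chain with at most $k$ elements. If $t\prec u$, we call $u$ a \emph{descendant} of $t$. Intervals always refer to the usual order $\le$.

\begin{lemma}\label{forest}
There is a forest $T$ of height $k$ with the following property. Let $H(t,m)\subset T$, for $t\le m$ in $T$, be sets with at most $K$ elements such that
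\begin{equation}\label{const}
H(t,m)=H(t,m+1)\qquad\text{unless }t\prec m+1 .
\end{equation}
Then there are $t_1\prec\dots\prec t_k$ and $t_k\le t_k'\le\dots\le t_1'\le m$ such that
\begin{equation}\label{miss}
\text{$H(t_j,m)$ misses $(t_j',m]$ and, if $j$ is not the last index, $[t_{j+1},t_{j+1}']$.}
\end{equation}
\end{lemma}

\begin{proof}
Call \emph{piece} a finite list of nodes, each with a declared parent, which is either an earlier node of the list or an external symbol. A copy of a piece has new nodes, the same internal structure and the same external parents.

For a piece $W$, a symbol $\alpha$ and $l\ge1$, we define a piece $\mathcal S_l(\alpha,W)$ by induction on $l$. Let $t$ be a new node with parent $\alpha$, and let $W_0$ be the concatenation of $K+1$ copies of $W$. If $l=1$, then $\mathcal S_1(\alpha,W)$ is $t$ followed by $W_0$. If $l>1$, put
\[
W_i=\mathcal S_{l-1}(t,W_{i-1})\qquad(1\le i\le K+1),
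\]
and let $\mathcal S_l(\alpha,W)$ be $t$ followed by $W_{K+1}$. Thus $\mathcal S_l(\alpha,W)$ consists of copies of $W$ and of descendants of $\alpha$ of generation at most $l$. We take $T=\mathcal S_k(\varnothing,W^*)$, where $\varnothing$ means ``no parent'' and $W^*$ is a single node with no parent.

It suffices to prove the following claim. \emph{If a copy of $\mathcal S_l(\alpha,W)$ occurs as an interval of $T$, then it contains nodes $t_1\prec\dots\prec t_l\le t_l'\le\dots\le t_1'$ and, after $t_1'$, an interval $W'$ which is a copy of $W$, such that \eqref{miss} holds for all $m\in W'$.}

We use induction on $l$. Let $t$ be the first node of the copy. If $l=1$, let $W_0'$ be the rest of the copy. If $l>1$, apply the induction hypothesis to $W_{K+1}$, then to the copy of $W_K$ that it provides, and so on. We obtain $K+1$ systems $t_2\prec\dots\prec t_l\le t_l'\le\dots\le t_2'$ with $t\prec t_2$, whose intervals $[t_2,t_2']$ are pairwise disjoint. We also obtain a copy $W_0'$ of $W_0$, lying after all of them, such that each system satisfies \eqref{miss} for all $m\in W_0'$.

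The external parents of $W$ precede $t$, so $W_0'$ contains no descendant of $t$. By \eqref{const}, the set $H(t,m)$ is the same for all $m\in W_0'$. It has at most $K$ elements. So it misses one of the $K+1$ copies $W'$ of $W$ that make up $W_0'$ and, if $l>1$, one of the $K+1$ intervals $[t_2,t_2']$. Keep that system, and put $t_1=t$ and $t_1'=\min W'-1$.
\end{proof}

From now on, $T=\{1,\dots,L\}$ is this forest.

\subsection{Absorbing translations}
Let $\Lambda$ be the group of finitely supported maps from $\Z$ to $\Z$, with standard generators $(\mathbf u_\sigma)_{\sigma\in\Z}$. We order $\Lambda$ by comparing two elements at the largest index where they differ. For $\sigma\in\Z$, the elements supported in $(-\infty,\sigma]$ form a subgroup which is an interval of $\Lambda$. Let $\rho_\sigma$ be the translation by $\mathbf u_\sigma$ on this subgroup and the identity elsewhere. It is an order automorphism of $\Lambda$. Let $\chi\in c_{00}(\Lambda)$ be the indicator of $0$.

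\begin{lemma}\label{absorb}
Let $J\subset\Z$ be finite, let $(c_\sigma)_{\sigma\in J}$ be real numbers and let $\eps>0$. There is $\theta\in c_{00}(\Lambda)$ such that $\theta(0)=1$ and
\[
\|\rho_\sigma\theta-\theta-c_\sigma\chi\|_s\le\eps\qquad(\sigma\in J).
\]
\end{lemma}

\begin{proof}
By induction on $|J|$, we build $\theta$ with support in the subgroup $\Lambda_J$ generated by the $\mathbf u_\sigma$, $\sigma\in J$. For $J=\varnothing$ take $\theta=\chi$.

Suppose that $\theta$ works for $J$, and add an index $\tau$ larger than all those in $J$. For $M\in\N$ and $i\in\Z$, put $\gamma_i=\max(1-|i|/M,0)$. Put $\theta^{(i)}=\theta$ if $i\ge0$, and $\theta^{(i)}=\theta+c_\tau\chi$ if $i<0$. Define
\[
\theta'(\mu+i\mathbf u_\tau)=\gamma_i\,\theta^{(i)}(\mu)\qquad(\mu\in\Lambda_J,\ i\in\Z),
\]
and $\theta'=0$ elsewhere. For $\sigma\in J$, the map $\rho_\sigma$ fixes the slices $i\ne0$, so $\rho_\sigma\theta'-\theta'=\rho_\sigma\theta-\theta$. On the $i$-th slice, $\rho_\tau\theta'-\theta'$ equals
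\[
(\gamma_{i-1}-\gamma_i)\,\theta^{(i-1)}+\gamma_i\,(\theta^{(i-1)}-\theta^{(i)}).
\]
The second term is $c_\tau\chi$ for $i=0$ and vanishes otherwise. Therefore
\[
\|\rho_\tau\theta'-\theta'-c_\tau\chi\|_s\le(2M)^{1/s}M^{-1}(\|\theta\|_s+|c_\tau|).
\]
Since $s>1$, this is at most $\eps$ when $M$ is large.
\end{proof}

We now replace each node of $T$ by infinitely many copies. For $u\in T$, let $\Omega_u$ be the set of pairs $\omega=(u,(\mu_t)_{t\preceq u})$ with $\mu_t\in\Lambda$. It is ordered lexicographically, the smallest $t$ being the most significant. Let $\Omega$ be the union of these sets, with $\Omega_1<\dots<\Omega_L$. The \emph{ancestors} of $\omega$ are its restrictions $(v,(\mu_t)_{t\preceq v})$, for $v\preceq u$. Let $\chi_u\in c_{00}(\Omega)$ be the indicator of $(u,0)$. For $z\in c_{00}(\Omega)$ put
\[
|z|=\sum_{u\in T}\|z|_{\Omega_u}\|_s .
\]

For $t\in T$ and $\sigma\in\Z$, define $\rho_{t,\sigma}:\Omega\to\Omega$ as follows. If $\omega\in\Omega_u$ with $t\preceq u$, and $\mu_v=0$ for all $v\prec t$, replace $\mu_t$ by $\rho_\sigma\mu_t$. Leave all other points fixed. Then $\rho_{t,\sigma}$ is an order automorphism that commutes with taking ancestors. It preserves each $\Omega_u$, and it fixes $\Omega_u$ pointwise unless $t\preceq u$.

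\begin{lemma}\label{window}
For each $R\in\N$ there is $B(R)<\infty$ with the following property. For every $u\in T$ and all integers $(\sigma_t)_{t\prec u}$, there is $w\in c_{00}(\Omega_u)$ such that $|w|\le B(R)$ and
\begin{align*}
|\rho_{u,\sigma}w-w-\sigma\chi_u|&\le1&&\text{if }|\sigma|\le R,\\
|\rho_{t,\sigma}w-w|&\le1&&\text{if }t\prec u\text{ and }|\sigma-\sigma_t|\le R .
\end{align*}
\end{lemma}

The important point is that $B(R)$ does not depend on the centres $\sigma_t$.

\begin{proof}
We take $w(u,(\mu_t))=\prod_{t\preceq u}\theta_t(\mu_t)$, where the $\theta_t$ are given by Lemma \ref{absorb} and are chosen in decreasing order of $t$. For $\theta_u$, use $J=[-R,R]$, $c_\sigma=\sigma$ and $\eps=1$. For $t\prec u$, use
\[
J=[\sigma_t-R,\sigma_t+R],\qquad c_\sigma=0,\qquad\eps=\prod_{t\prec v\preceq u}\|\theta_v\|_s^{-1}.
\]
Since $\theta_v(0)=1$ for all $v$, we have, for $t\preceq u$,
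\[
\rho_{t,\sigma}w-w=\Big(\bigotimes_{v\prec t}\chi\Big)\otimes(\rho_\sigma\theta_t-\theta_t)\otimes\bigotimes_{t\prec v\preceq u}\theta_v .
\]
This gives both inequalities. The shift of indices on $\Lambda$ fixes $0$ and conjugates $\rho_\sigma$ to $\rho_{\sigma+1}$. So each $\theta_t$ can be taken to be a shift of the function chosen when all the centres are $0$. Then $|w|=\prod\|\theta_t\|_s$ does not depend on the centres.
\end{proof}

\subsection{Random base points}
We choose positive integers $\delta_L,\delta_{L-1},\dots,\delta_1$, in this order. Write $R_u=2Q\sum_{i\ge u}\delta_i$, with $R_{L+1}=0$. We require that $\delta_m$ be a multiple of every $\delta_i$ with $i>m$, and that
\begin{equation}\label{scales}
\delta_m\ge Q\Big(L^2+LR_{m+1}+\sum_{u>m}B(R_u)\Big).
\end{equation}
The right-hand side involves only the $\delta_i$ with $i>m$, so this is possible.

Let $\xi_{t,i}$, for $1\le t\le i\le L$, be independent random variables, with $\xi_{t,i}$ uniform on $\{1,\dots,Q\delta_i\}$. Put $S_t(m)=\sum_{i=t}^m\xi_{t,i}$. Let $w_u$ be the vector given by Lemma \ref{window} for $u$, $R_u$ and the centres $\sigma_t=S_t(u-1)$, $t\prec u$. We make this choice as a fixed function of the centres. The base points are
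\[
z_m=\sum_{u\le m}\big(w_u+S_u(m)\chi_u\big)\qquad(m\in T).
\]
By \eqref{scales},
\begin{equation}\label{close}
|z_{m'}-z_m|\le\delta_m/Q\qquad(m\le m').
\end{equation}

The laws of these points are almost invariant under certain translations. Let $m\le m'$ and let $c_t\ge0$, for $t\le m$, be integers. Assume that $c_t=0$ whenever $t$ has a descendant in $(m,m']$. The vector $w_u$ depends only on the $\xi_{t,i}$ with $t\prec u$ and $i<u$. Hence replacing each $\xi_{t,m}$ by $\xi_{t,m}+c_t$ replaces $z_{m'}$ by $z_{m'}+\sum c_t\chi_t$. The new values leave the allowed range with probability at most $\sum c_t/(Q\delta_m)$. Therefore, if $0\le\Phi\le\beta$ at the points concerned,
\begin{equation}\label{shift}
\EE\,\Phi\Big(z_{m'}+\sum c_t\chi_t\Big)\le\EE\,\Phi(z_{m'})+\frac{\beta}{Q\delta_m}\sum c_t .
\end{equation}

Finally, consider all vectors $z+\sum_{t\in T}c_t\chi_t$, where $z$ is a possible value of some $z_m$ and the $c_t$ are integers with $|c_t|\le R_1$. Let $\mathcal Z$ consist of these vectors and of their images under the maps $\rho_{t,\sigma}$ with $|\sigma|\le R_1$. This set is finite. It contains every point at which the map $F$ below is estimated.

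\subsection{Proof of Proposition \ref{key}}
Since $X$ is reflexive, there is a weakly null tree $(x_{\nb})$ in $S_X$ all of whose branches satisfy
\begin{equation}\label{branch}
\Big|\,\Big\|\sum_{j=1}^ka_jx_{(n_1,\dots,n_j)}\Big\|-\|a\|_e\Big|\le1/D\qquad(a\in[-N,N]^k).
\end{equation}
Put $x_{\nb}=0$ when $\nb$ is not increasing. If $\omega\in\Omega$ has ancestors $\omega_1<\dots<\omega_j=\omega$, let $x_\omega(n)=x_{(n_{\omega_1},\dots,n_{\omega_j})}$. For $z\in c_{00}(\Omega)$, let
\[
x(z)=\sum_\omega z(\omega)x_\omega\in\B(\Omega,X).
\]

The functions $x(z)$, $z\in\mathcal Z$, depend on a common finite set of variables. Restricted to increasing tuples, they form a finite family of bounded maps. Take $\M$ and $f$ from Definition \ref{rep} for this family, extend $f$ by zero to $X$, and choose a free ultrafilter $\U$ containing $\M$. (If $f$ is a coarse Lipschitz embedding of all of $X$, any free ultrafilter will do.) Put
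\[
F(z)=f\circ x(z)\in\B(\Omega,Y).
\]
For $z,z'\in\mathcal Z$, inequality \eqref{cl} applies generically, so
\begin{equation}\label{Fcl}
\|x(z-z')\|-1\le\|F(z)-F(z')\|\le D\|x(z-z')\|+1 .
\end{equation}
The proper ancestors of the points of $\Omega_u$ precede $\Omega_u$. Once their variables are fixed, the $x_\omega$ with $\omega\in\Omega_u$ are weakly null sequences in distinct variables. Lemma \ref{array} therefore gives $\|x(z)\|\le C_X|z|$, whence
\begin{equation}\label{Flip}
\|F(z)-F(z')\|\le A|z-z'|+1\qquad(z,z'\in\mathcal Z).
\end{equation}

For $0\le m\le L$, write $E_m=E_{\Omega_1\cup\dots\cup\Omega_m}$. For an interval $I=[u,v]$ of $T$ put $P_I=E_v-E_{u-1}$, and put $P_\varnothing=0$. Since $\rho_{t,\sigma}$ commutes with taking ancestors, $F(\rho_{t,\sigma}z)=\rho_{t,\sigma}F(z)$. So \eqref{inv} gives
\begin{equation}\label{Finv}
E_mF(\rho_{t,\sigma}z)=E_mF(z)\qquad(m<t).
\end{equation}
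We study the difference quotients
\[
\Delta_t^m(z)=\delta_m^{-1}\big(F(z+\delta_m\chi_t)-F(z)\big)\qquad(t\le m).
\]
They have norm at most $2A$, by \eqref{Flip}.

\medskip\noindent
\textbf{Step 1: there are no early movements.} We claim that, for every value of $z_m$,
\begin{equation}\label{early}
\|E_{t-1}\Delta_t^m(z_m)\|\le\eta .
\end{equation}
Let $c\in\{0,\delta_m\}$, and write $z_m+c\chi_t=w+\sum_{v\le m}\sigma_v\chi_v$ with $w=\sum_{u\le m}w_u$. We have $|\sigma_v|\le R_v$, and $|\sigma_v-S_v(u-1)|\le R_u$ whenever $v\prec u\le m$. By the choice of the $w_u$,
\[
|\rho_{v,\sigma_v}w-w-\sigma_v\chi_v|\le L\qquad(v\le m).
\]
Let $v_1<\dots<v_l$ be the nodes $v\le m$ with $t\preceq v$. For $0\le i\le l$ put
\[
z^{(i)}=z_m+c\chi_t-\sum_{j>i}\sigma_{v_j}\chi_{v_j}.
\]
The vector $z^{(i-1)}-w$ involves no $\chi_v$ with $v_i\preceq v$, so it is fixed by $\rho_{v_i,\sigma_{v_i}}$. Hence $|\rho_{v_i,\sigma_{v_i}}z^{(i-1)}-z^{(i)}|\le L$. By \eqref{Flip} and \eqref{Finv},
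\[
\|E_{t-1}(F(z^{(i)})-F(z^{(i-1)}))\|\le2AL .
\]
Summing over $i$, we see that $E_{t-1}F(z_m+c\chi_t)$ is within $2AL^2$ of $E_{t-1}F(z^{(0)})$. Since $v_1=t$, the vector $z^{(0)}$ does not depend on $c$. So the left side of \eqref{early} is at most $4AL^2/\delta_m\le4A/Q\le\eta$.

\medskip\noindent
\textbf{Step 2: comparison of scales.} For an interval $I$ of $T$, put
\[
\pi_t^m(I)=\EE\|P_I\Delta_t^m(z_m)\| .
\]
Suppose that $t\le m\le m'$ and that $t$ has no descendant in $(m,m']$. We claim that
\begin{equation}\label{mono}
\pi_t^m(I)\le\pi_t^{m'}(I)+\eta .
\end{equation}
By \eqref{close} and \eqref{Flip}, $\|\Delta_t^m(z_m)-\Delta_t^m(z_{m'})\|\le4A/Q$. By telescoping, $\Delta_t^m(z_{m'})$ is the average of the vectors
\[
\Delta_t^{m'}(z_{m'}+i\delta_{m'}\chi_t),\qquad0\le i<\delta_m/\delta_{m'} .
\]
Apply \eqref{shift} to each of them, with $\Phi=\|P_I\Delta_t^{m'}(\cdot)\|\le4A$. Since $\|P_I\|\le2$, we get $\pi_t^m(I)\le8A/Q+\pi_t^{m'}(I)+4A/Q$. This proves \eqref{mono}.

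\medskip\noindent
\textbf{Step 3: choice of a branch.} Let $I_1,\dots,I_l$ be disjoint intervals of $T$. Complete them to a partition of $T$ into intervals, and apply Lemma \ref{blocks} and the lower estimate in $Y$. For every $\varphi\in\B(\Omega,Y)$ we get
\[
\sum_i\|P_{I_i}\varphi\|^q\le C^q\|\varphi-E_0\varphi\|^q\le(2C\|\varphi\|)^q .
\]
By Jensen's inequality, $\sum_i\pi_t^m(I_i)^q\le(4CA)^q$. So there are at most $K$ pairwise disjoint intervals $I$ with $\pi_t^m(I)>\eta$. It follows that some set $H_0(t,m)$ of at most $K$ points meets all such intervals: repeatedly choose the smallest right endpoint of an interval that has not yet been met.

Put $H(t,m)=H_0(t,m')$, where $m'\ge m$ is the largest element of $T$ such that $t$ has no descendant in $(m,m']$. Then \eqref{const} holds. By \eqref{mono},
\begin{equation}\label{light}
\pi_t^m(I)\le2\eta\qquad\text{for every interval $I$ that misses }H(t,m).
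\end{equation}
Take $t_j$, $t_j'$ and $m$ from Lemma \ref{forest}. Let $I_j=[t_j,t_j']$ and $I_{k+1}=\varnothing$, and put $\Pi_j=P_{I_j}-P_{I_{j+1}}$.

The function $\Delta=\Delta_{t_j}^m(z_m)$ depends only on variables in $\Omega_1\cup\dots\cup\Omega_m$. Thus $E_m\Delta=\Delta$, and
\[
\Delta-\Pi_j\Delta=E_{t_j-1}\Delta+P_{I_{j+1}}\Delta+P_{(t_j',m]}\Delta .
\]
Let $\Phi_j(z)=\|(\mathrm{Id}-\Pi_j)\Delta_{t_j}^m(z)\|$. By \eqref{early}, \eqref{miss} and \eqref{light}, we have $\EE\,\Phi_j(z_m)\le5\eta$.

\medskip\noindent
\textbf{Step 4: the grid.} For $a\in\{0,\dots,N\}^k$, put $y(a)=\delta_m\sum_ja_j\chi_{t_j}$. Apply \eqref{shift} with $m'=m$ and $\Phi_j\le10A$. This gives
\[
\EE\,\Phi_j(z_m+y(a))\le5\eta+10AkN/Q\le6\eta .
\]
The sum of these expectations over $j$ and $a$ is at most $1/N$. So some value $z$ of $z_m$ satisfies $\Phi_j(z+y(a))\le1/N$ for all $j$ and $a$. Define
\[
G(a)=\delta_m^{-1}\big(F(z+y(a))-F(z)\big).
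\]

The forest has height $k$, so $t_1\prec\dots\prec t_k$ is a full branch of it. Hence $(x(\chi_{t_j}))_{j=1}^k$ is generically a branch of the tree $(x_{\nb})$. Property (i) now follows from \eqref{branch} and \eqref{Fcl}.

Finally, let $\Gamma_0,\dots,\Gamma_{2k}$ be the sets $\Omega_1\cup\dots\cup\Omega_u$ for
\[
u=t_1-1,\ \dots,\ t_k-1,\ t_k',\ t_k',\ t_{k-1}',\ \dots,\ t_1' .
\]
Then $\sD_j+\sD_{2k+1-j}=\Pi_j$. If $a'-a$ is the $j$-th unit vector, then $G(a')-G(a)=\Delta_{t_j}^m(z+y(a))$. Its distance to $V_j$ is at most $\Phi_j(z+y(a))\le1/N$. This is property (ii). \qed

\end{document}
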